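\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\TT}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Fpb}{\overline{\mathbb{F}}_p}
\newcommand{\OK}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Aa}{\mathfrak{a}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
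\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Lie}{Lie}

\title[Eisenstein congruences on groups with discrete series]{Congruences between Eisenstein series and cusp forms on groups with discrete series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F33; Secondary 11F75, 11F80}

\begin{document}

\begin{abstract}
Let $G$ be a semisimple group over $\Q$ such that $G(\R)$ has discrete series, and let $p$ be any prime. We consider Eisenstein series induced from cusp forms of regular weight on Levi subgroups that also have discrete series. We prove that their Hecke eigensystems are points of the $p$-adic Hecke algebra of cusp forms of the same level. No Shimura variety is needed, so the result covers the split groups of types $G_2$, $F_4$, $E_7$ and $E_8$. When $G$ is split and simply connected, we deduce that every odd mod-$p$ Galois representation with values in a Borel subgroup of the dual group comes from a cusp form. At sufficiently small level, the congruent cusp forms make up a positive proportion of all cusp forms of large weight. The proofs rest on a formula for the failure of Weyl antisymmetry in the $p$-adic interpolation of cuspidal traces.
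\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
An odd sum of two mod-$p$ characters of $\Gal(\overline{\Q}/\Q)$ is attached to an Eisenstein series. It is classical that it is attached to a cusp form as well; see \cite{BM} for a precise statement. On larger groups, congruences between Eisenstein series and cusp forms modulo arbitrary powers of $p$ drive the constructions of Galois representations by Harris, Lan, Taylor and Thorne \cite{HLTT} and by Scholze \cite{Scholze}. These congruences come from the geometry of a Shimura variety, through the Hasse invariant or a substitute for it.

Many groups have discrete series, and hence an abundance of cohomological cusp forms, but no Shimura variety. Examples are the split groups of types $G_2$, $F_4$, $E_7$ and $E_8$, and the rational forms of $\mathrm{SO}(2n,1)$ and $\mathrm{Sp}(n,1)$ for $n\geq 2$. Are Eisenstein series on such a group congruent to cusp forms? We show that they are whenever the inducing Levi subgroup also has discrete series.

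Following Arthur \cite{Arthur}, call a connected reductive $\Q$-group $G$ \textit{cuspidal} if $G_\R$ has a maximal torus that is compact modulo the maximal $\Q$-split central torus $A_G$. A semisimple group is cuspidal exactly when $G(\R)$ has discrete series. Split tori and $\GL_2$ are cuspidal too. Fix a cuspidal group $G$, a prime $p$, and a level $K=\prod_\ell K_\ell\subset G(\A_f)$. Let $\OK$ be the ring of integers of $\CC_p\cong\CC$, with maximal ideal $\pp$. Let $\TT$ be the spherical Hecke algebra over $\OK$, taken away from a finite set of primes that contains $p$.

An eigensystem of $\TT$ is \textit{regular cuspidal of level $K$} if it occurs in the cuspidal cohomology of level $K$ with coefficients in an algebraic representation of regular highest weight. Such an eigensystem comes from a cuspidal automorphic representation that is a discrete series at infinity.

\begin{theoremA}\label{thmA:limit}
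Let $P$ be a parabolic $\Q$-subgroup of $G$ whose Levi quotient $M$ is cuspidal. Let $\pi$ be a cuspidal automorphic representation of $M$ that is cohomological of regular weight. Suppose that $\theta$ is an eigensystem of $\TT$ on the $K$-invariants of the unnormalized induction $\Ind_P^G\pi_f$. Then, for every $n\geq 1$, there are regular cuspidal eigensystems $\theta_1,\dots,\theta_r$ of level $K$ and scalars $b_1,\dots,b_r\in\CC_p$ such that
\[
\theta(t)\equiv b_1\theta_1(t)+\dots+b_r\theta_r(t) \bmod p^n\OK\qquad\text{for all } t\in\TT.
\]
In particular, $\theta \bmod p^n$ factors through the Hecke algebra of a finite-dimensional space of cusp forms of level $K$, and $\theta$ is congruent modulo $\pp$ to a regular cuspidal eigensystem of level $K$.
\end{theoremA}

There is no hypothesis on $p$ or on any $L$-value, and the level is not raised, even at $p$. Only the weight changes. For the split group of type $G_2$, the theorem applies to every parabolic subgroup.

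Taking $P$ to be a Borel subgroup settles the Borel-valued case of Serre's modularity problem, in its cuspidal form, for split simply connected groups with discrete series. These are the groups whose simple factors have type $A_1$, $B_n$, $C_n$, $D_{2n}$, $G_2$, $F_4$, $E_7$ or $E_8$. For such a group, the half-sum $\rho$ of the positive roots is a cocharacter of the dual group $\hat G$. A homomorphism $\Gal(\overline{\Q}/\Q)\to\hat G(\Fpb)$ is \textit{odd} if $p=2$ or if it sends complex conjugation to a conjugate of $\rho(-1)$.

\begin{theoremA}\label{thmA:serre}
Let $G$ be split, semisimple, simply connected and cuspidal. Let $\bar r\colon\Gal(\overline{\Q}/\Q)\to\hat G(\Fpb)$ be continuous and odd, with image in a Borel subgroup. Then there is a cuspidal automorphic representation $\Pi$ of $G$ such that
\begin{enumerate}[label=(\roman*)]
\item $\Pi_\infty$ is a discrete series representation;
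\item $\Pi$ is unramified at $p$ and at every prime where $\bar r$ is unramified;
\item for each $\ell\neq p$ at which $\bar r$ is unramified, the Satake parameter of $\Pi_\ell$ reduces modulo $\pp$ to the semisimple class of $\bar r(\mathrm{Frob}_\ell)$.
\end{enumerate}
\end{theoremA}

For instance, if $\bar r$ is unramified outside $p$, then $\Pi$ has level one.

We can also count the congruent cusp forms. Let $Y_K$ be the locally symmetric space of level $K$, and let $2q(G)$ be its dimension. For a mod-$p$ eigensystem $\bar\theta$, put
\[
\chi(\bar\theta)\coloneqq\sum_i(-1)^i\dim H^i(Y_K,\Fpb)_{\bar\theta},
\]
where the subscript denotes the generalized eigenspace.

\begin{theoremA}\label{thmA:proportion}
Suppose that $K$ is neat and that $K_p$ is a pro-$p$ group. Then $(-1)^{q(G)}\chi(\bar\theta)\geq0$ for every $\bar\theta$. The inequality is strict if and only if $\bar\theta$ lifts to a regular cuspidal eigensystem of level $K$. For an algebraic representation $V$ of regular highest weight $\lambda$, the part of the cuspidal cohomology of $V$ on which $\TT$ acts by lifts of $\bar\theta$ has dimension
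\[
|\chi(\bar\theta)|\dim V+O(\|\lambda\|^{d-1}),
\]
where $d$ is the number of positive roots of $G$.
\end{theoremA}

At such a level, Theorems \ref{thmA:limit} and \ref{thmA:proportion} show that each of our Eisenstein series is congruent to a positive proportion of all cusp forms, as $\lambda$ tends to infinity along a regular ray.

\subsection{Summary of proof techniques}\label{subsec:summary}
We never construct a cusp form directly. Instead we regard the trace of $\TT$ on cusp forms as a function of the weight and continue it $p$-adically beyond the dominant chamber. The Eisenstein series appear when we compare its values on the two sides of a wall. Weights are indexed by $\nu=\lambda+\rho$ throughout.

\subsubsection{Interpolating Lefschetz numbers}
Let $a(\nu)$ be the alternating trace of $\TT$ on the full cohomology of weight $\nu$. A single finite complex of free modules over the group ring of an open subgroup of $K_p$ computes this cohomology in all weights. Hence $a(\nu)(t)$ is the value of the character of weight $\nu$ on an element of the group algebra of $K_p$ that does not depend on $\nu$. The Weyl character formula then extends $a$ to a continuous function on all weights, and
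\begin{equation}\label{eq:antisymmetryintro}
a(\nu)+a(s_\beta\nu)=0
\end{equation}
for each simple reflection $s_\beta$.

\subsubsection{The cuspidal trace}
A formula of Franke \cite{Franke} writes $a(\nu)$ as a signed sum of cuspidal traces on Levi subgroups. By induction, the cuspidal trace $\hat c(\nu)$ of $G$ extends continuously as well. When we substitute Franke's formula in \eqref{eq:antisymmetryintro}, the Levi subgroups of corank at least two cancel. What remains is our main technical result; see Corollary \ref{cor:reflection}.

\begin{theorem*}[Reflection Formula]
For every weight $\nu$ and every simple root $\beta$, the functional $-\hat c(\nu)-\hat c(s_\beta\nu)$ is a sum of interpolated cuspidal traces induced from maximal parabolic subgroups, each with coefficient $+1$.
\end{theorem*}

\subsubsection{Positivity}
The functional $-\hat c(\nu)-\hat c(s_\beta\nu)$ is a limit of combinations of cuspidal eigensystems. Since all the coefficients in the Reflection Formula are equal, no Eisenstein eigensystem can cancel. This gives Theorem \ref{thmA:limit} for maximal parabolic subgroups, and the general case follows by induction. For Theorem \ref{thmA:proportion}, we show that the number of cusp forms lifting $\bar\theta$ is a polynomial in $\nu$. The same signs force its leading term to be antisymmetric, and hence to be a multiple of the Weyl dimension polynomial.

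\subsection{An example, and the limits of the method}
Take $G=\SL_2$ and level one. For a square $n$ prime to $p$ and an even $k\geq4$, let $t_k$ be $n^{(1-k)/2}$ times the trace of $T_n$ on $S_k(\SL_2(\Z))$. The Eichler--Selberg formula reads
\[
t_k=u_k-\frac12\sum_{m\mid n}\left(\frac{\min(m,n/m)}{\sqrt n}\right)^{k-1},
\]
where $u_k$ is a fixed combination of values of the character of $\mathrm{Sym}^{k-2}$. The right side makes sense for every even $k$, and $u_{2-k}=-u_k$. Hence
\[
t_k+t_{2-k}=-n^{(1-k)/2}\sigma_{k-1}(n).
\]
Up to the sign, this is the normalized eigenvalue of the Eisenstein series of weight $k$, as the Reflection Formula predicts.

Our method sees only Euler characteristics. It says nothing about Levi subgroups that are not cuspidal, such as $\GL_n$ for $n\geq 3$, or about torsion classes with $\chi(\bar\theta)=0$. It gives no control on slopes. We also do not claim that a single cusp form is congruent to $\theta$ modulo $p^n$.

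\subsection{A brief comparison with earlier work}
For Shimura varieties, the geometric methods of \cite{HLTT,Scholze,GK} reach Levi subgroups and torsion classes that ours do not. As far as we know, there was no general result of this kind for other groups. On the Galois side, Fakhruddin, Khare and Patrikis \cite{FKP} lift many reducible representations to irreducible geometric ones, at the cost of extra ramification. For exceptional groups these lifts are not known to be automorphic.

The closest method is that of Urban \cite{Urban}, who uses Franke's formula to interpolate cuspidal traces of finite slope. Sections \ref{sec:interpolation} and \ref{sec:eisenstein} follow his plan, except that we omit the Hecke operators at $p$, which would break the Weyl symmetry. The $p$-adic use of a trace formula goes back to Koike \cite{Koike}. Gulotta \cite{Gulotta} pointed out that the parabolic subgroups in Franke's formula vary with the weight inside a Weyl chamber; Lemma \ref{lem:changeP} deals with this here. Using Urban's theory, Mundy \cite{Mundy} deforms certain Eisenstein series on $G_2$ into cuspidal families of finite slope. That conclusion is finer than ours, but it assumes a root number condition and a case of Arthur's multiplicity formula.

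The Reflection Formula is a global counterpart of the wall-crossing relation for stable discrete series characters, which underlies \cite[\S4]{Arthur} and \cite{GKM}. The count in Theorem \ref{thmA:proportion} begins with a filtration argument of the kind used by Ash and Stevens \cite{AS}. The technique of counting all the forms in a residue class by freeness, and then removing the Eisenstein series, is used for modular curves of prime-square level by Lang, Pollack and Wake \cite{LPW} and by Lang, M\"uller and Palvannan \cite[\S3.4]{LMP}.

\subsection{Leitfaden}
Section \ref{sec:hecke} collects preliminaries. Section \ref{sec:interpolation} interpolates the full Lefschetz number, and Section \ref{sec:eisenstein} interpolates its cuspidal part. The Reflection Formula is proved in Section \ref{sec:reflection}. Theorems \ref{thmA:limit}, \ref{thmA:serre} and \ref{thmA:proportion} are deduced from it in Sections \ref{subsec:proofA}, \ref{subsec:proofB} and \ref{subsec:proofC}, respectively.

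\subsection{Notation}
Fix a prime $p$ and an isomorphism $\CC\cong\CC_p$. The following notation applies to any connected reductive $\Q$-group $G$, and in particular to Levi subgroups. Parabolic and Levi subgroups are defined over $\Q$, while Borel subgroups and maximal tori are taken over $\CC$ unless we say otherwise. We write $\cP(M)$ for the set of parabolic subgroups with Levi factor $M$. The \textit{corank} of $M$ is $\dim A_M-\dim A_G$. A maximal $\R$-torus $T$ of $G$ is \textit{elliptic} if $T/A_G$ is $\R$-anisotropic. Any two elliptic tori are conjugate under $G(\R)$.

Let $K_\infty$ be a maximal compact subgroup of $G(\R)$, not just its identity component. Put $\mathfrak X_G=G(\R)/K_\infty A_G(\R)^0$ and $q(G)=\frac12\dim\mathfrak X_G$. A \textit{level} is a compact open subgroup $K=\prod_\ell K_\ell$ of $G(\A_f)$ that is hyperspecial outside a fixed finite set $\Sigma\ni p$. We set $Y_K=G(\Q)\backslash\mathfrak X_G\times G(\A_f)/K$. The Hecke algebra $\TT=\TT_G$ consists of the compactly supported $K^\Sigma$-biinvariant functions $G(\A_f^\Sigma)\to\OK$, where $K^\Sigma$ has volume one.

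Let $X$ be the character group of the abstract Cartan of $G_\CC$, and let $W$ be the Weyl group. The set of \textit{weights} is $\Lambda_G=\rho+X$. A weight $\nu$ is \textit{dominant} if $\langle\nu,\gamma^\vee\rangle\geq1$ for all positive roots $\gamma$. It is \textit{regular} if all these pairings are at least $2$. For dominant $\nu$, let $V_\nu$ be the irreducible representation of highest weight $\nu-\rho$. We give $\Lambda_G$ the topology generated by the sets $\nu+mX$ with $m\geq1$. The regular weights are dense, since $\nu+2jm\rho$ is regular for large $j$.

\section{Hecke algebras and cohomology}\label{sec:hecke}
Section \ref{subsec:eigensystems} explains how to extract a single eigensystem from a trace. The other two subsections recall what we need about parabolic induction and Euler characteristics.

\subsection{Generalities about eigensystems}\label{subsec:eigensystems}
An \textit{eigensystem} is an $\OK$-algebra homomorphism $\TT\to\CC_p$. It is \textit{integral} if its image is $\OK$. A \textit{mod-$p$ eigensystem} is an $\OK$-algebra homomorphism $\TT\to\Fpb$. Let $\cB$ be the Banach space of $\OK$-linear maps $\varphi\colon\TT\to\CC_p$ for which $\|\varphi\|=\sup_t|\varphi(t)|$ is finite.

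\begin{lemma}\label{lem:separate}
Let $\varphi=\sum_{i=1}^r m_i\theta_i$, where the $\theta_i$ are distinct eigensystems and $m_i\in\CC_p^\times$. Suppose that $\varphi\in\cB$.
\begin{enumerate}[label=(\roman*)]
\item Each $\theta_i$ is integral. If $\varphi$ lies in the closed span of some set of integral eigensystems, then so does each $\theta_i$.
\item For a mod-$p$ eigensystem $\bar\theta$, let $\langle\varphi,\bar\theta\rangle$ be the sum of the $m_i$ over those $i$ for which $\theta_i$ lifts $\bar\theta$. Then $|\langle\varphi,\bar\theta\rangle|\leq\|\varphi\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Chinese remainder theorem in $\TT[1/p]$, there is $s\in\TT$ with $\theta_i(s)\neq0$ and $\theta_j(s)=0$ for $j\neq i$. The operator $\psi\mapsto\psi(s\,\cdot)$ is bounded on $\cB$ and multiplies each eigensystem by a scalar. It sends $\varphi$ to a nonzero multiple of $\theta_i$. A bounded eigensystem is integral, so (i) follows.

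For (ii), choose $t\in\TT$ such that $\theta_i(t)$ is congruent to $1$ modulo $\pp$ when $\theta_i$ lifts $\bar\theta$, and to $0$ otherwise. Then $\varphi(t^{p^j})$ tends to $\langle\varphi,\bar\theta\rangle$.
\end{proof}

By (ii), the functional $\langle\,\cdot\,,\bar\theta\rangle$ extends continuously to the closed span of all integral eigensystems.

\subsection{Parabolic induction}
Let $P=MU$ be a parabolic subgroup, and let $\tau$ be an admissible representation of $M(\A_f)$. We write $\Ind_P\tau$ for its unnormalized induction to $G(\A_f)$. This is the normalized induction of $\tau\otimes|\rho_P|^{-1}$, where $\rho_P$ is the half-sum of the roots in $U$.

For $g\in G(\Q_\Sigma)$, let $K_{M,g}$ be the image of $P(\A_f)\cap gKg^{-1}$ in $M(\A_f)$. It is a level for $M$. The Iwasawa decomposition outside $\Sigma$ gives
\begin{equation}\label{eq:mackey}
(\Ind_P\tau)^K=\bigoplus_{g\in P(\Q_\Sigma)\backslash G(\Q_\Sigma)/K_\Sigma}\tau^{K_{M,g}}.
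\end{equation}
The sum is finite, and $\TT_G$ acts on it through the unnormalized Satake homomorphism $S_P\colon\TT_G\to\TT_M$. Composition with $S_P$ does not increase the norm of a functional.

\subsection{Euler characteristics}
For dominant $\nu$, we define two virtual admissible representations of $G(\A_f)$:
\begin{align*}
e^G(\nu)&\coloneqq\sum_i(-1)^i\Bigl[\varinjlim_K H^i(Y_K,V_\nu)\Bigr],\\
e^G_{(2)}(\nu)&\coloneqq\sum_\pi\sum_i(-1)^i\dim H^i(\Lie(G/A_G),K_\infty;\pi_\infty\otimes V_\nu)\,[\pi_f].
\end{align*}
Here $\pi$ runs, with multiplicity, over the discrete automorphic representations such that $A_G(\R)^0$ acts trivially on $\pi_\infty\otimes V_\nu$. We call $\pi$ \textit{cohomological of weight $\nu$} if one of the groups in the second line is nonzero. Let $a(\nu)=a_K^G(\nu)$ and $c(\nu)=c_K^G(\nu)$ be the traces of $\TT$ on the $K$-invariants of $e^G(\nu)$ and $e^G_{(2)}(\nu)$.

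\begin{lemma}\label{lem:EP}
Let $\nu$ be dominant.
\begin{enumerate}[label=(\roman*)]
\item If $G$ is not cuspidal, then $e^G_{(2)}(\nu)=0$.
\item Suppose that $G$ has an elliptic torus $T$. If $\delta$ is a $\Q$-rational character of $G$ that is positive on $T(\R)$, then $e^G_{(2)}(\nu+\delta)=e^G_{(2)}(\nu)\otimes|\delta|^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the Cartan decomposition as $\Lie G(\R)=\Lie K_\infty\oplus\Lie A_G(\R)\oplus\mathfrak s$. The coefficient of $\pi$ equals
\[
\sum_i(-1)^i\dim\Hom_{K_\infty}(\wedge^i\mathfrak s,\pi_\infty\otimes V_\nu),
\]
and the character of $\sum_i(-1)^i\wedge^i\mathfrak s$ is $k\mapsto\det(1-k\mid\mathfrak s)$.

Suppose that this determinant is nonzero at $k$. Then the centralizer of $k$ has Lie algebra inside $\Lie K_\infty\oplus\Lie A_G(\R)$. Since $k$ is semisimple, a maximal $\R$-torus of its connected centralizer is maximal in $G$ and contains $k$. Thus $k$ lies in an elliptic torus. This proves (i).

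In (ii), it shows that the coefficient is unchanged when $\pi_\infty\otimes V_\nu$ is twisted by $\sgn\delta$. Now $V_{\nu+\delta}=V_\nu\otimes\delta$, and $\pi\mapsto\pi\otimes|\delta|^{-1}$ matches the representations that occur for $\nu$ with those that occur for $\nu+\delta$. This matching twists $\pi_\infty\otimes V_\nu$ by $\sgn\delta$, which gives (ii).
\end{proof}

Suppose that $G$ is cuspidal and $\nu$ is regular. By Vogan and Zuckerman \cite{VZ}, if $\pi$ is cohomological of weight $\nu$, then $\pi_\infty$ is a discrete series modulo the center, and its cohomology lies in degree $q(G)$. By Wallach \cite{Wallach}, such a $\pi$ is cuspidal. Hence
\begin{equation}\label{eq:regular}
e^G_{(2)}(\nu)=(-1)^{q(G)}[\cS^G(\nu)],
\end{equation}
where $\cS^G(\nu)$ is the cuspidal cohomology of weight $\nu$. We put $\hat c\coloneqq(-1)^{q(G)}c$. For regular $\nu$, the functional $\hat c(\nu)$ is the trace of $\TT$ on $\cS^G(\nu)^K$.

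\section{Interpolating Lefschetz numbers}\label{sec:interpolation}
The aim of this section is Corollary \ref{cor:acontinuous}, which continues $a$ to all weights. For any $\nu\in\Lambda_G$, let
\[
\mathrm{ch}_\nu\coloneqq\frac{\sum_{w\in W}\sgn(w)e^{w\nu}}{\sum_{w\in W}\sgn(w)e^{w\rho}}\in\Z[X]^W.
\]
This is a virtual character of $G$, and it is the character of $V_\nu$ when $\nu$ is dominant. We evaluate it on $K_p\subset G(\CC_p)$ and extend it linearly to the abstract group ring $\OK[K_p]$.

\subsection{A group ring valued Lefschetz number}

\begin{proposition}\label{prop:groupring}
There is an integer $b\geq1$ with the following property. For each $t\in\TT$, there is $z_t\in\OK[K_p]$ such that $a(\nu)(t)=b^{-1}\mathrm{ch}_\nu(z_t)$ for all dominant $\nu$.
\end{proposition}

\begin{proof}
Choose a torsion-free open normal subgroup $K'_p\subset K_p$. Put $K'=K_p'K^p$ and $b=[K:K']$. Give $G(\A_f)$ the discrete topology, and let
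\[
\tilde Y=G(\Q)\backslash\mathfrak X_G\times G(\A_f)/K^p.
\]
Then $\tilde Y\to Y_{K'}$ is a covering with group $K'_p$. By Borel and Serre \cite{BS}, the space $Y_{K'}$ has the homotopy type of a finite complex. So the complex $C_\bullet$ of singular $\OK$-chains on $\tilde Y$ is homotopy equivalent to a bounded complex $C'_\bullet$ of finite free right $\OK[K'_p]$-modules.

Let $K_p$ act on $V_\nu$ through $G(\CC_p)$. The cohomology $H^*(Y_{K'},V_\nu)$ is computed by the $\OK$-linear maps $f\colon C_\bullet\to V_\nu$ that satisfy $f(yk')=k'^{-1}f(y)$ for $k'\in K'_p$. The operator $t$ is induced by a $K_p$-equivariant endomorphism $\tilde t$ of $C_\bullet$ that does not depend on $\nu$. For $k\in K_p$, the operator $kt$ sends $f$ to $y\mapsto kf(\tilde t(y)k)$.

Transport the semilinear map $y\mapsto\tilde t(y)k$ to $C'_\bullet$, and choose bases. In each degree, $kt$ now acts on a power of $V_\nu$ through a matrix with entries in $\OK[K_p]$ that is independent of $\nu$. The alternating trace of $kt$ is therefore $\mathrm{ch}_\nu(z_{t,k})$, where $z_{t,k}$ is the alternating sum of the diagonal entries of these matrices. Take $z_t=\sum_kz_{t,k}$, where $k$ runs over representatives of $K_p/K_p'$.
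\end{proof}

\subsection{Continuity in the weight}

\begin{lemma}\label{lem:periodic}
For each $n\geq1$, there is $m\geq1$ such that $\mathrm{ch}_{\nu+m\delta}(k)\equiv\mathrm{ch}_\nu(k)\bmod p^n$ for all $\nu\in\Lambda_G$, $\delta\in X$ and $k\in K_p$.
\end{lemma}

\begin{proof}
Let $E/\Q_p$ be a finite extension that splits $G$. The irreducible representations of $G$ are defined over $E$ and contain $K_p$-stable lattices. So every element of $\Z[X]^W$ takes values in $\OK_E$ on $K_p$.

Write $\prod_{w\in W}(z-e^{w\delta})=\sum_jr_jz^j$. The $r_j$ lie in $\Z[X]^W$, the leading one is $1$, and $r_0$ is a unit. We have $\sum_jr_je^{\nu+j\delta}=0$ for every $\nu$, and antisymmetrizing gives $\sum_jr_j\mathrm{ch}_{\nu+j\delta}=0$. Hence the sequence $j\mapsto\mathrm{ch}_{\nu+j\delta}(k)$ satisfies a linear recurrence whose companion matrix lies in $\GL_{|W|}(\OK_E)$. We may take $m$ to be the order of $\GL_{|W|}(\OK_E/p^n)$.
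\end{proof}

\begin{corollary}\label{cor:acontinuous}
The function $a$ extends to a continuous function $\Lambda_G\to\cB$, and $a(w\nu)=\sgn(w)a(\nu)$ for all $w\in W$.
\end{corollary}

\begin{proof}
Define $a(\nu)(t)=b^{-1}\mathrm{ch}_\nu(z_t)$ for all $\nu$. This is bounded by $|b|^{-1}$ and is antisymmetric in $\nu$. By Lemma \ref{lem:periodic}, it is continuous in $\nu$, uniformly in $t$. It is linear in $t$ for dominant $\nu$, and hence for all $\nu$ by density.
\end{proof}

\section{The Eisenstein contribution}\label{sec:eisenstein}
From now on $G$ is cuspidal. In this section we rewrite Franke's formula so that its index set does not depend on the weight. This requires a comparison of the parabolic subgroups with a given Levi factor, which is governed by real roots.

\subsection{Real roots}
Let $M$ be a cuspidal Levi subgroup, and let $T$ be a maximal torus of $M$. The space $X^*(T)_\Q$ is the direct sum of two subspaces. The first, $\Aa_M^*$, is spanned by the $\Q$-rational characters of $M$. The second is spanned by the characters that are trivial on $A_M$. Let $\sigma$ act by $+1$ on the first and by $-1$ on the second.

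When $T$ is elliptic in $M$, the involution $\sigma$ is complex conjugation, so it permutes the roots of $G$. Conjugating by $M(\CC)$ shows that it permutes them for every $T$. A root $\gamma$ is \textit{real} for $M$ if $\sigma\gamma=\gamma$, \textit{imaginary} if $\sigma\gamma=-\gamma$, and \textit{complex} otherwise. The imaginary roots are the roots of $M$.

The real roots form a root system $R$. If $M\neq G$, then an elliptic torus of $M$ is not maximally compact in $G$, so $R$ is nonempty \cite[Proposition 6.70]{Knapp}. For $P\in\cP(M)$, let $\Phi_P$ be the set of roots in its unipotent radical. This set is stable under $\sigma$. The set $R_P\coloneqq R\cap\Phi_P$ is a positive system in $R$, and every positive system arises in this way.

\begin{lemma}\label{lem:cayley}
Let $\alpha\in R$, and let $M_\alpha$ be the centralizer of $A=(A_M\cap\ker\alpha)^0$. Then $M_\alpha$ is a cuspidal Levi subgroup in which $M$ has corank one. The elements of $R$ that are roots of $M_\alpha$ are $\pm\alpha$. The real roots for $M_\alpha$ are the elements of $R$ orthogonal to $\alpha$.
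\end{lemma}

\begin{proof}
We have $A\subset A_{M_\alpha}\subset A_M\cap\ker\alpha$, so $A_{M_\alpha}=A$. Take $T$ elliptic in $M$. The root groups of $\pm\alpha$ are defined over $\R$. They generate a split subgroup of $M_{\alpha,\R}$ of rank one, which commutes with $(T\cap\ker\alpha)^0$. The product of $(T\cap\ker\alpha)^0$ with an anisotropic maximal torus of this subgroup is an elliptic torus of $M_\alpha$.

The elements of $\Aa_M^*$ that are trivial on $A$ form the line $\Q\alpha$, which proves the second claim. Finally, $\Aa_{M_\alpha}^*$ is a hyperplane in $\Aa_M^*$ that is killed by $\alpha^\vee$, which proves the third.
\end{proof}

\subsection{Changing the parabolic subgroup}
For $P,P'\in\cP(M)$, the difference $\rho_P-\rho_{P'}$ is the sum of the roots in $\Phi_P\smallsetminus\Phi_{P'}$. It is a $\Q$-rational character of $M$. Write $P\sim P'$ if this character is positive on $T(\R)$ for $T$ elliptic in $M$.

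The complex roots in $\Phi_P\smallsetminus\Phi_{P'}$ occur in conjugate pairs. Therefore
\begin{equation}\label{eq:signs}
\sgn(\rho_P-\rho_{P'})=\prod_{\gamma\in R_P\smallsetminus R_{P'}}\sgn\gamma\qquad\text{on } T(\R).
\end{equation}
For a Borel subgroup $B\supset T$ of $G$, let $\ell(P,B)$ be the number of $B$-negative roots in $\Phi_P$. The same pairing gives
\begin{equation}\label{eq:parity}
\ell(P,B)-\ell(P',B)\equiv|\Phi_P\smallsetminus\Phi_{P'}|\equiv|R_P\smallsetminus R_{P'}|\bmod 2.
\end{equation}

Fix a Borel subgroup of $M$ containing $T$, and use it to identify $T$ with the abstract Cartan of $M$. Let $\mu\in\rho_P+\Lambda_M$ be such that $\mu-\rho_P$ is dominant. These conditions do not depend on $P$. Let $I_P(\mu)$ be the trace of $\TT$ on the $K$-invariants of $\Ind_Pe^M_{(2)}(\mu-\rho_P)$. By \eqref{eq:mackey},
\begin{equation}\label{eq:IP}
I_P(\mu)=\sum_gc^M_{K_{M,g}}(\mu-\rho_P)\circ S_P.
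\end{equation}

\begin{lemma}\label{lem:changeP}
If $P\sim P'$, then $I_P(\mu)=I_{P'}(\mu)$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:EP}(ii), applied to $M$ and $\delta=\rho_P-\rho_{P'}$, gives
\[
e^M_{(2)}(\mu-\rho_{P'})\otimes|\rho_{P'}|^{-1}=e^M_{(2)}(\mu-\rho_P)\otimes|\rho_P|^{-1}.
\]
So the two functionals are traces on normalized inductions of the same virtual representation. The character of a normalized induction does not depend on the choice of parabolic subgroup in $\cP(M)$ \cite{vanDijk}.
\end{proof}

The next lemma lets us replace a parabolic subgroup by one that is suited to induction in stages through $M_\alpha$.

\begin{lemma}\label{lem:pair}
Let $P\in\cP(M)$, and let $\alpha$ be a simple root of $R_P$. Let $P'\in\cP(M)$ satisfy $R_{P'}=s_\alpha R_P$, and let $Q\in\cP(M_\alpha)$ satisfy $R_Q=R_P\cap\alpha^\perp$. Let $P_1$ and $P_2$ be the two elements of $\cP(M)$ contained in $Q$, numbered so that $\alpha\in\Phi_{P_1}$. Then
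\begin{enumerate}[label=(\roman*)]
\item $|R_P\smallsetminus R_{P_1}|$ is even;
\item either $P\sim P_1$ and $P'\sim P_2$, or $P\sim P_2$ and $P'\sim P_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $R_P\smallsetminus\{\alpha\}$ is stable under $s_\alpha$, because $\alpha$ is simple. So is $R_{P_1}\smallsetminus\{\alpha\}=R\cap\Phi_Q$, because $\alpha$ is a root of $M_\alpha$. By Lemma \ref{lem:cayley} and the hypothesis on $Q$, these two sets contain the same roots orthogonal to $\alpha$. Hence $s_\alpha$ acts on $R_P\smallsetminus R_{P_1}$ without fixed points, which proves (i).

Since $\gamma+s_\alpha\gamma=2\gamma-\langle\gamma,\alpha^\vee\rangle\alpha$, each orbit contributes a power of $\sgn\alpha$ to \eqref{eq:signs}. Thus $\sgn(\rho_P-\rho_{P_1})$ is either trivial or equal to $\sgn\alpha$. Also $R_P\smallsetminus R_{P'}=R_{P_1}\smallsetminus R_{P_2}=\{\alpha\}$, so both $\rho_P-\rho_{P'}$ and $\rho_{P_1}-\rho_{P_2}$ have sign $\sgn\alpha$. This gives (ii).
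\end{proof}

\subsection{Franke's formula}

\begin{definition}
A \textit{datum} is a pair $(M,B)$, where $M$ is a Levi subgroup and $B$ is a Borel subgroup of $G$ that contains a maximal torus $T$ of $M$. We identify two data if one is obtained from the other by conjugating the pair by $G(\Q)$ and conjugating $B$ by $M(\CC)$. Let $\cD$ be the finite set of data for which $M$ is cuspidal.
\end{definition}

The group $B$ identifies $T$ with the abstract Cartan of $G$. We write $\nu_B$ for the image in $X^*(T)_\Q$ of $\nu\in X_\Q$. Weights of $M$ are always taken with respect to $B\cap M$. For each $P\in\cP(M)$, the map $\nu\mapsto\nu_B-\rho_P$ is then a homeomorphism $\Lambda_G\to\Lambda_M$ that sends dominant weights to dominant weights.

\begin{lemma}\label{lem:stabilizer}
If $g\in G(\Q)$ normalizes $M$ and preserves the $M(\CC)$-conjugacy class of $B$, then $g\in M(\Q)$.
\end{lemma}

\begin{proof}
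After multiplying $g$ by an element of $M(\CC)$, we may assume that it normalizes $B$, and hence $B\cap M$. After multiplying by an element of $B\cap M$, we may assume that it also normalizes $T$. It then lies in $T(\CC)$. So the original $g$ lies in $M(\CC)$.
\end{proof}

\begin{theorem}[{Franke \cite[Theorem 19 and \S7.7]{Franke}}]\label{thm:franke}
Let $\nu$ be dominant. For a datum $(M,B)$, let $\cP_\nu(M,B)$ be the set of $P\in\cP(M)$ whose closed positive chamber contains the projection of $-\nu_B$ to $\Aa_M^*$. Then
\[
e^G(\nu)=\sum_{(M,B)}\frac1{|\cP_\nu(M,B)|}\sum_{P\in\cP_\nu(M,B)}(-1)^{\ell(P,B)}\Ind_Pe^M_{(2)}(\nu_B-\rho_P).
\]
\end{theorem}

The formula is usually written as a sum over standard parabolic subgroups $P$ and Kostant representatives $w$, with each term divided by the number of closed chambers that contain the projection of $-w\nu$. By Lemma \ref{lem:stabilizer}, such a pair $(P,w)$ is the same as a datum together with an element of $\cP(M)$. Under this dictionary, $w\nu=\nu_B$ and $\ell(w)=\ell(P,B)$. See also \cite{Taibi} for a recent treatment.

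For $x=(M,B)\in\cD$, say that $P\in\cP(M)$ is \textit{adapted} to $x$ if $R_P$ consists of the $B$-negative real roots. For such a $P$, set
\[
F_x(\nu)\coloneqq(-1)^{\ell(P,B)}I_P(\nu_B).
\]
This does not depend on the adapted $P$, by \eqref{eq:signs}, \eqref{eq:parity} and Lemma \ref{lem:changeP}. There is a unique datum $x_0$ with $M=G$, and $F_{x_0}=c$.

\begin{corollary}\label{cor:ccontinuous}
The functions $c$, $I_P$ and $F_x$ extend uniquely to continuous $\cB$-valued functions of all weights. For every $\nu\in\Lambda_G$, we have
\begin{equation}\label{eq:franke}
a(\nu)=\sum_{x\in\cD}F_x(\nu).
\end{equation}
\end{corollary}

\begin{proof}
First let $\nu$ be dominant. By Lemma \ref{lem:EP}(i), only the data in $\cD$ contribute to Theorem \ref{thm:franke}. If $P\in\cP_\nu(M,B)$ and $\gamma\in R_P$, then $\gamma^\vee$ is a cocharacter of $A_M$, so $\langle\nu_B,\gamma^\vee\rangle\leq0$. Hence $\gamma$ is $B$-negative, and $P$ is adapted. This proves \eqref{eq:franke} for dominant $\nu$.

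We now argue by induction on $\dim G$. For $M\neq G$, the function $I_P$ extends by \eqref{eq:IP}, and therefore so does $F_x$ for $x\neq x_0$. By Corollary \ref{cor:acontinuous}, the function $c=a-\sum_{x\neq x_0}F_x$ extends too. Uniqueness follows from the density of the dominant weights.
\end{proof}

By density, Lemma \ref{lem:changeP} and the transitivity of induction remain valid for the extended functions.

\section{The reflection formula}\label{sec:reflection}
Fix a simple root $\beta$. We evaluate \eqref{eq:franke} at $\nu$ and at $s_\beta\nu$, and add the results. Say that a datum $x=(M,B)\in\cD$ is \textit{real}, \textit{imaginary} or \textit{complex} according to the type of the root $\beta_B$ for $M$. We treat the three types separately.

\subsection{Complex and real data}
Suppose that $x=(M,B)$ is not imaginary. Let $B'$ be the reflection of $B$ in $\beta_B$, and put $x'=(M,B')$. The map $x\mapsto x'$ is an involution that preserves the type. The only roots whose signs differ for $B$ and $B'$ are $\pm\beta_B$. Hence $B'\cap M=B\cap M$. We also have $(s_\beta\nu)_{B'}=\nu_B$.

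For real $x$, choose $P$ adapted to $x$ and $P'$ adapted to $x'$, and define
\[
E_x(\nu)\coloneqq(-1)^{\ell(P,B)}\bigl(I_P(\nu_B)+I_{P'}(\nu_B)\bigr).
\]

\begin{lemma}\label{lem:cross}
The sum $F_x(\nu)+F_{x'}(s_\beta\nu)$ is $0$ if $x$ is complex, and is $E_x(\nu)$ if $x$ is real.
\end{lemma}

\begin{proof}
Let $P$ be adapted to $x$. Exactly one of $\pm\beta_B$ lies in $\Phi_P$, so $\ell(P,B')=\ell(P,B)\pm1$. If $x$ is complex, then $P$ is also adapted to $x'$, and the two terms cancel. If $x$ is real, then $R_P\smallsetminus R_{P'}=\{-\beta_B\}$. In that case \eqref{eq:parity} gives $\ell(P',B')\equiv\ell(P,B)\bmod2$.
\end{proof}

\subsection{Imaginary data}
Let $\cD^1_\beta(G)$ be the set of real data of corank one. If $y=(M,B)$ is any real datum, then $y^+\coloneqq(M_{\beta_B},B)$ is an imaginary datum by Lemma \ref{lem:cayley}. If $x=(L,B)$ is imaginary, then $\beta_B$ is a simple root of $L$ for $B\cap L$, and we denote this simple root of $L$ by $\beta$ again.

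\begin{lemma}\label{lem:fibers}
Let $x=(L,B)$ be imaginary. The real data $y$ with $y^+=x$ are in bijection with $\cD^1_\beta(L)$. The element $(M,B_L)$ of $\cD_\beta^1(L)$ corresponds to $(M,\tilde B)$, where $\tilde B$ is the unique $L(\CC)$-conjugate of $B$ with $\tilde B\cap L=B_L$.
\end{lemma}

\begin{proof}
The stabilizer of $B$ in $L$ is $B\cap L$. So intersection with $L$ identifies the $L(\CC)$-conjugates of $B$ with the Borel subgroups of $L$. Whether a root of $L$ is real for $M$ does not depend on whether we view $M$ in $L$ or in $G$. If $M$ has corank one in $L$ and $\alpha$ is such a root, then $M_\alpha=L$. Thus the stated map takes values in the fiber over $x$.

It is surjective, since any $y$ in the fiber has a representative $(M,\tilde B)$ with $M_{\beta_{\tilde B}}=L$ and with $\tilde B$ conjugate to $B$ under $L(\CC)$. An element of $G(\Q)$ that identifies two such representatives normalizes $L$ and preserves the $L(\CC)$-conjugacy class of $B$. By Lemma \ref{lem:stabilizer}, it lies in $L(\Q)$. This proves injectivity.
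\end{proof}

\subsection{The cancellation}

\begin{theorem}\label{thm:reflection}
For all $\nu\in\Lambda_G$, we have
\[
c(\nu)+c(s_\beta\nu)=-\sum_{y\in\cD^1_\beta(G)}E_y(\nu).
\]
\end{theorem}

\begin{proof}
We use induction on $\dim G$, for all levels at once. By Corollary \ref{cor:acontinuous}, equation \eqref{eq:franke} and Lemma \ref{lem:cross},
\begin{equation}\label{eq:total}
0=a(\nu)+a(s_\beta\nu)=\sum_{x\text{ imaginary}}\Bigl(F_x(\nu)+F_x(s_\beta\nu)+\sum_{y^+=x}E_y(\nu)\Bigr).
\end{equation}
The theorem says that the summand for $x_0$ vanishes. It is therefore enough to show that all the other summands vanish.

Let $x=(L,B)$ be imaginary with $L\neq G$, and let $Q$ be adapted to $x$. The reflection in $\beta_B$ fixes $\rho_Q$, so it sends $\nu_B-\rho_Q$ to $(s_\beta\nu)_B-\rho_Q$. Apply the theorem for $L$ to the weight $\nu_B-\rho_Q$ at each level $K_{L,g}$. Then compose with $S_Q$ and sum over $g$. By Lemma \ref{lem:fibers} and the transitivity of induction, we get
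\begin{equation}\label{eq:inductive}
F_x(\nu)+F_x(s_\beta\nu)=-\sum_{y^+=x}(-1)^{\ell(P_1,\tilde B)}\bigl(I_{P_1}(\nu_{\tilde B})+I_{P_2}(\nu_{\tilde B})\bigr).
\end{equation}
Here $y=(M,\tilde B)$ is as in Lemma \ref{lem:fibers}, and $P_1,P_2$ are the two elements of $\cP(M)$ contained in $Q$, with $-\beta_{\tilde B}\in\Phi_{P_1}$. We have used the identities
\[
\rho_{P_i}=\rho_{P_i\cap L}+\rho_Q\qquad\text{and}\qquad\ell(P_1,\tilde B)=\ell(P_1\cap L,\tilde B\cap L)+\ell(Q,B).
\]

Fix such a $y$. Let $P$ be adapted to $y$, let $P'$ be adapted to $y'$, and put $\alpha=-\beta_{\tilde B}$. Then $\alpha$ is a simple root of $R_P$, and $R_{P'}=s_\alpha R_P$. The group $Q$ is also adapted to $(L,\tilde B)$, so $R_Q=R_P\cap\alpha^\perp$ by Lemma \ref{lem:cayley}. Hence Lemma \ref{lem:pair} applies. Its first part and \eqref{eq:parity} give $\ell(P_1,\tilde B)\equiv\ell(P,\tilde B)\bmod 2$. Its second part and Lemma \ref{lem:changeP} give $I_{P_1}+I_{P_2}=I_P+I_{P'}$. So the right side of \eqref{eq:inductive} is $-\sum_{y^+=x}E_y(\nu)$, and the summand for $x$ in \eqref{eq:total} is zero.
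\end{proof}

It remains to compute the signs. Put $\hat I_P\coloneqq(-1)^{q(M)}I_P$.

\begin{corollary}[Reflection Formula]\label{cor:reflection}
For all $\nu\in\Lambda_G$, we have
\begin{equation}\label{eq:reflection}
-\hat c(\nu)-\hat c(s_\beta\nu)=\sum_{(M,B)\in\cD^1_\beta(G)}\ \sum_{P\in\cP(M)}\hat I_P(\nu_B).
\end{equation}
For each $(M,B)$ in the sum, the roots of $M$ are the roots orthogonal to $\beta_B$. Consequently, if $\langle\nu,\gamma^\vee\rangle\geq2$ for all positive roots $\gamma$ orthogonal to $\beta$, then every term $\hat I_P(\nu_B)$ is the trace of $\TT$ on $(\Ind_P\cS^M(\nu_B-\rho_P))^K$.
\end{corollary}

\begin{proof}
Let $(M,B)\in\cD^1_\beta(G)$. Put $\alpha=\beta_B$, and let $P=MU$ be adapted. Since $M$ has corank one, $\sigma$ acts on the span of the roots as $-s_\alpha$. This gives the description of the roots of $M$.

As $\alpha$ is simple for $B$, the involution $\sigma$ reverses the $B$-sign of every root in $\Phi_P\smallsetminus\{-\alpha\}$. Hence $\ell(P,B)=(\dim U+1)/2$. On the other hand, $\dim\mathfrak X_G=\dim\mathfrak X_M+\dim U+1$. So $\ell(P,B)=q(G)-q(M)$, and \eqref{eq:reflection} follows from Theorem \ref{thm:reflection}.

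The character $\rho_P$ is orthogonal to the coroots of $M$. So the last hypothesis makes every weight $\nu_B-\rho_P$ regular, and we conclude by \eqref{eq:regular}.
\end{proof}

\section{Deducing congruences}\label{sec:congruences}
We now prove the three theorems of the introduction. Let $\cC(G,K)\subset\cB$ be the closed span of the regular cuspidal eigensystems of level $K$. These eigensystems are integral, by Corollary \ref{cor:ccontinuous} and Lemma \ref{lem:separate}. Since the regular weights are dense,
\begin{equation}\label{eq:inC}
\hat c(\nu)\in\cC(G,K)\qquad\text{for all }\nu\in\Lambda_G.
\end{equation}

\subsection{Approximating Eisenstein series}\label{subsec:proofA}

\begin{theorem}\label{thm:limit}
Let $M$ be a cuspidal Levi subgroup, let $P\in\cP(M)$, and let $\kappa$ be a regular weight of $M$. Every eigensystem $\theta$ that occurs in $(\Ind_P\cS^M(\kappa))^K$ lies in $\cC(G,K)$. Equivalently, $\cC(M,K_{M,g})\circ S_P\subset\cC(G,K)$ for all $g$.
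\end{theorem}

\begin{proof}
The two statements are equivalent by \eqref{eq:mackey} and the continuity of composition with $S_P$. We use induction on the corank of $M$. There is nothing to prove in corank zero.

Suppose that the corank is one. Choose a real root for $M$, and a Borel subgroup $B$ for which this root is simple. Write the root as $\beta_B$, so that $(M,B)\in\cD^1_\beta(G)$. Let $\nu\in\Lambda_G$ be the weight with $\nu_B-\rho_P=\kappa$. Since $\kappa$ is regular, $\nu$ satisfies the last hypothesis of Corollary \ref{cor:reflection}. The right side of \eqref{eq:reflection} is therefore a finite sum of eigensystems with positive multiplicities, and $\theta$ is one of them. The left side lies in $\cC(G,K)$ by \eqref{eq:inC}. Lemma \ref{lem:separate}(i) gives $\theta\in\cC(G,K)$.

Now suppose that the corank is larger. Choose a simple root $\alpha$ of $R_P$, and put $L=M_\alpha$. By Lemma \ref{lem:cayley}, the set $R_P\cap\alpha^\perp$ is a positive system of real roots for $L$. So it equals $R_Q$ for some $Q\in\cP(L)$. By Lemma \ref{lem:pair}, we have $P\sim P_i$ for some $P_i\in\cP(M)$ contained in $Q$. The weight $\kappa'=\kappa+\rho_P-\rho_{P_i}$ is regular. By Lemma \ref{lem:changeP} and the linear independence of eigensystems, $\theta$ occurs in
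\[
(\Ind_{P_i}\cS^M(\kappa'))^K=\bigl(\Ind_Q\Ind^L_{P_i\cap L}\cS^M(\kappa')\bigr)^K.
\]
Hence $\theta=\theta_L\circ S_Q$, where $\theta_L$ occurs in $(\Ind^L_{P_i\cap L}\cS^M(\kappa'))^{K_{L,g}}$ for some $g$. The corank one case, applied to $L$, shows that $\theta_L\in\cC(L,K_{L,g})$. The inductive hypothesis, applied to $Q$, then shows that $\theta\in\cC(G,K)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA:limit}]
The displayed congruence restates Theorem \ref{thm:limit}. It shows that $\theta$ is integral and that it maps $\bigcap_i\ker\theta_i$ into $p^n\OK$. This gives the factorization modulo $p^n$.

Let $\bar\theta$ be the reduction of $\theta$. The prime ideal $\ker\bar\theta$ contains $\bigcap_i\ker\theta_i$, so it contains $\ker\theta_i$ for some $i$. For every $t\in\TT$ we have $t-\theta_i(t)\in\ker\theta_i$. Hence $\theta(t)\equiv\theta_i(t)\bmod\pp$.
\end{proof}

\begin{remark}
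Regularity of $\kappa$ can be weakened. By \eqref{eq:inC} and Lemma \ref{lem:separate}, any eigensystem with nonzero multiplicity in $c^M_{K_{M,g}}(\kappa)$, for $\kappa$ dominant, lies in $\cC(M,K_{M,g})$. So Theorem \ref{thm:limit} applies to it. When $M=\GL_2$, this covers the newforms of weight two.
\end{remark}

\subsection{Reducible Galois representations}\label{subsec:proofB}
We only need to find an Eisenstein series to which Theorem \ref{thmA:limit} applies. Oddness is the condition that makes its inducing character cohomological.

\begin{proof}[Proof of Theorem \ref{thmA:serre}]
Use the Chevalley model of $G$ over $\Z$. Let $P=TU$ be a Borel subgroup over $\Z$ with $T$ split, so that the dual torus is $\hat T=X\otimes\mathbb G_m$. After conjugating $\bar r$ into the standard Borel subgroup and projecting to $\hat T$, we may assume that $\bar r$ takes values in $\hat T(\Fpb)$. This preserves semisimple classes and introduces no ramification. If $p$ is odd, we conjugate by $W$ so that complex conjugation maps to $\rho(-1)$.

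By class field theory, we may view $\bar r$ as a character of $\hat\Z^\times$, with arithmetic Frobenius at $\ell$ corresponding to the class of $\ell$. Write $\bar r(u)=\bar\psi(u)\,\eta(u\bmod p)$, where $\eta\in X$ and $\bar\psi$ has conductor $N$ prime to $p$. If $p=2$, take $\eta=\rho$. Let $\psi\colon(\Z/N\Z)^\times\to\hat T(\OK)$ be the Teichm\"uller lift of $\bar\psi$. Then
\begin{equation}\label{eq:odd}
\psi(-1)=(\eta-\rho)(-1).
\end{equation}
For odd $p$, this holds because both sides have order at most two and agree modulo $\pp$. For $p=2$, both sides are trivial.

Let $\pi_\psi$ be the finite order character of $T(\Q)\backslash T(\A)$ whose parameter at $\ell\nmid N$ is $\psi(\ell)$. Put $\pi=\pi_\psi\otimes|\eta-\rho|^{-1}$. By \eqref{eq:odd}, the character $\pi_\infty\otimes(\eta-\rho)$ of $T(\R)$ is trivial. So $\pi$ is cohomological of weight $\eta-\rho$, and every weight of a torus is regular.

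Let $K$ be the preimage of $U(\Z/N\Z)$ in $G(\hat\Z)$, and let $\Sigma$ be the set of primes dividing $Np$. The group $K_{T,1}$ consists of the elements of $T(\hat\Z)$ that are trivial modulo $N$, and it fixes $\pi_f$. So $(\Ind_P\pi_f)^K\neq0$ by \eqref{eq:mackey}. Moreover, $\Ind_P\pi_f$ is the normalized induction of $\pi_\psi\otimes|\eta|^{-1}$. Its Satake parameter at $\ell\nmid Np$ is $\psi(\ell)\eta(\ell)$, which reduces to $\bar r(\mathrm{Frob}_\ell)$.

By Theorem \ref{thmA:limit}, its eigensystem is congruent modulo $\pp$ to that of a cuspidal representation $\Pi$ with $\Pi_f^K\neq0$ and with $\Pi_\infty$ a discrete series. Since $\ell\in\OK^\times$, the Satake isomorphism identifies the Hecke algebra at $\ell$ with $\OK[\hat T]^W$ \cite{Gross}. Hence the two Satake parameters have the same reduction modulo $\pp$.
\end{proof}

\subsection{Counting congruent cusp forms}\label{subsec:proofC}
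Assume that $K$ is neat and that $K_p$ is pro-$p$. Both properties pass to the levels $K_{M,g}$. Let
\[
\Delta(\nu)=\prod_{\gamma>0}\frac{\langle\nu,\gamma^\vee\rangle}{\langle\rho,\gamma^\vee\rangle}
\]
be the Weyl dimension polynomial, which is homogeneous of degree $d$.

\begin{lemma}\label{lem:polynomial}
For each $\bar\theta$, the function $\nu\mapsto\langle c(\nu),\bar\theta\rangle$ on $\Lambda_G$ is a polynomial over $\Q$ in the pairings $\langle\nu,\gamma^\vee\rangle$. It differs from $\chi(\bar\theta)\Delta(\nu)$ by a polynomial of degree less than $d$. It is zero for all but finitely many $\bar\theta$.
\end{lemma}

\begin{proof}
Polynomials over $\Q$ are continuous on $\Lambda_G$, so it suffices to treat dominant $\nu$. Choose a $K_p$-stable $\OK_E$-lattice $\mathcal L$ in $V_\nu$, where $E/\Q_p$ is finite and large enough to contain all the Hecke eigenvalues that occur. Let $\varpi$ be a uniformizer of $E$.

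Localize the long exact sequence for multiplication by $\varpi$ on $\mathcal L$ at $\bar\theta$. This shows that $\langle a(\nu),\bar\theta\rangle$ is the Euler characteristic of $H^*(Y_K,\mathcal L/\varpi)_{\bar\theta}$. Since $K_p$ is pro-$p$, the module $\mathcal L/\varpi$ has a filtration with trivial graded pieces. Therefore
\[
\langle a(\nu),\bar\theta\rangle=\chi(\bar\theta)\Delta(\nu).
\]
Now let $x=(M,B)\neq x_0$. By \eqref{eq:IP} and induction on $\dim G$, the function $\langle F_x(\nu),\bar\theta\rangle$ is a polynomial in the pairings of $\nu_B$ with the coroots of $M$. Its degree is at most the number of positive roots of $M$, and it vanishes for all but finitely many $\bar\theta$. The lemma follows from \eqref{eq:franke}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA:proportion}]
Put $h(\nu)=\langle\hat c(\nu),\bar\theta\rangle$, viewed as a polynomial on $X_\R$. For regular $\nu$, it is the dimension that we want to estimate. Thus $h\neq0$ if and only if $\bar\theta$ lifts to a regular cuspidal eigensystem of level $K$. If $h=0$, then $\chi(\bar\theta)=0$ by Lemma \ref{lem:polynomial}. By the same lemma, it remains to show that $h\neq0$ implies $(-1)^{q(G)}\chi(\bar\theta)>0$.

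Let $m\leq d$ be the degree of $h$. For a simple root $\beta$, put
\[
h_\beta(\nu)=-h(\nu)-h(s_\beta\nu).
\]
By Corollary \ref{cor:reflection}, the polynomial $h_\beta$ is nonnegative at regular weights. By the same corollary and Lemma \ref{lem:polynomial} for the Levi subgroups, it depends only on the pairings of $\nu$ with the coroots orthogonal to $\beta$. Hence it is invariant under translation by $\R\beta$.

Let $h^\circ$ and $h_\beta^\circ$ be the homogeneous parts of degree $m$ of $h$ and $h_\beta$. Letting $\nu$ tend to infinity along regular rays shows that both are nonnegative on the closed dominant chamber. On the face $\langle\nu,\beta^\vee\rangle=0$ of this chamber we have $h_\beta^\circ=-2h^\circ$, so both vanish there. The face is Zariski dense in its hyperplane, and $h_\beta^\circ$ is invariant under translation by $\R\beta$. It follows that $h_\beta^\circ=0$.

We have shown that $h^\circ(s_\beta\nu)=-h^\circ(\nu)$ for every simple root $\beta$. So $h^\circ$ is antisymmetric under $W$, and is therefore divisible by $\Delta$. This forces $m=d$, and then $h^\circ=(-1)^{q(G)}\chi(\bar\theta)\Delta$ by Lemma \ref{lem:polynomial}. Since $h^\circ$ is nonzero and is nonnegative on the dominant chamber, we conclude that $(-1)^{q(G)}\chi(\bar\theta)>0$.
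\end{proof}

\end{document}
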